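\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Log-concavity for contingency tables]{Log-concavity of the number of
contingency tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of non-negative integer matrices with given row
and column sums is log-concave along every line in the space of margins.
This answers Barvinok's question on the Brunn--Minkowski inequality for
contingency tables in the case of two pairs of margins. The result holds
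for all totally unimodular systems with log-concave weights, and it has a
coefficientwise $q$-analogue.
\end{abstract}
\maketitle

\section{Introduction}

Let $R=(r_1,\ldots,r_m)$ and $C=(c_1,\ldots,c_n)$ be vectors of
non-negative integers with the same sum $N$. A \emph{contingency table}
with \emph{margins} $(R,C)$ is an $m\times n$ matrix $(x_{ij})$ of
non-negative integers with row sums $R$ and column sums $C$. Given a
non-negative real matrix $W=(w_{ij})$ we put
\[
T(R,C;W)=\sum_{(x_{ij})}\ \prod_{i,j} w_{ij}^{x_{ij}},
\]
where the sum is over all such tables and $0^0=1$. When every $w_{ij}$
equals $1$ this is the number of tables, which we denote by $T(R,C)$.

If the entries are allowed to be real and the sum is replaced by an
integral, then the result is a log-concave function of the margins by the
Pr\'ekopa--Leindler inequality. Barvinok~\cite{Barvinok07} asked whether
the same holds in the discrete setting.

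\begin{question}\label{Barvinok}
Let $(R,C)$ and $(R_1,C_1),\ldots,(R_k,C_k)$ be integer margins with
$(R,C)=\sum_i \alpha_i(R_i,C_i)$, where the $\alpha_i$ are positive and
sum to $1$. Is it true that
\[
T(R,C;W)\geq \prod_{i=1}^k T(R_i,C_i;W)^{\alpha_i}\,?
\]
\end{question}

Barvinok proved this inequality up to a factor of the form $N^{O(m+n)}$.
Exact inequalities were later found in special directions. Huh, Matherne,
M\'esz\'aros and St.~Dizier~\cite{HMMS22} showed that the closely related
Kostant partition function is log-concave along lines parallel to a root
$e_i-e_j$. The Lorentzian polynomials of Br\"and\'en, Leake and
Pak~\cite{BLP23} give log-concavity for tables when units are moved from
one row sum to another. To our knowledge the question has remained open
for general directions, even when $k=2$ and all weights equal $1$. We
answer it for $k=2$.

\begin{theorem}\label{Tables}
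Let $(R,C)$, $(R_1,C_1)$ and $(R_2,C_2)$ be integer margins such that
$(R,C)=\alpha(R_1,C_1)+(1-\alpha)(R_2,C_2)$, where $0<\alpha<1$. Then for
every non-negative matrix $W$,
\[
T(R,C;W)\geq T(R_1,C_1;W)^{\alpha}\,T(R_2,C_2;W)^{1-\alpha}.
\]
\end{theorem}

Our main result is more general and needs some notation. Given
$x,x',y\in\Z^n$, we say that $y$ lies \emph{between} $x$ and $x'$ if
$\min(x_j,x'_j)\leq y_j\leq\max(x_j,x'_j)$ for every $j$. A function
$g:\Z\to[0,\infty)$ is \emph{log-concave} if
\begin{equation}\label{lc}
g(x)g(x')\leq g(y)\,g(x+x'-y)
\quad\text{whenever $y$ lies between $x$ and $x'$.}
\end{equation}
Equivalently, the support of $g$ is an interval and
$g(x-1)g(x+1)\leq g(x)^2$ for all $x$. By a \emph{weight} on $\Z^n$ we
mean a function $f(x)=f_1(x_1)\cdots f_n(x_n)$ in which every factor $f_j$
is log-concave and finitely supported. For an integer matrix $A$ with $n$
columns and an integer vector $b$ we define
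\[
Z_f(b;q)=\sum_{x\in\Z^n:\ Ax=b} f(x)\,q_1^{x_1}\cdots q_n^{x_n},
\]
and we let $Z_f(b)$ be the value of this Laurent polynomial at
$q_1=\cdots=q_n=1$. The notation $P\ll Q$ means that $Q-P$ has no negative
coefficient. Recall that $A$ is \emph{totally unimodular} if all its square
submatrices have determinant $0$, $1$ or $-1$.

\begin{theorem}\label{TU}
Let $A$ be totally unimodular and let $f$ be a weight. Let $a,b,c,d$ be
integer vectors such that $a+b=c+d$ and $c=\alpha a+(1-\alpha)b$, where
$0<\alpha<1$. Then
\begin{equation}\label{main}
Z_f(a;q)\,Z_f(b;q)\ll Z_f(c;q)\,Z_f(d;q).
\end{equation}
Moreover, $Z_f(c)\geq Z_f(a)^{\alpha}Z_f(b)^{1-\alpha}$.
\end{theorem}

Some condition on $A$ is necessary. For example, the equation
$x_1+2x_2=b$ has $1$, $1$ and $2$ non-negative integer solutions for
$b=0,1,2$.

The most familiar totally unimodular matrices are the incidence matrices
of directed graphs. There $x$ assigns an integer to each arc and $(Ax)_v$
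is the outflow minus the inflow at the vertex $v$. Take an arc from each
row to each column, with $f_{ij}(x)=w_{ij}^x$ on a long enough interval
$[0,M]$ and $f_{ij}(x)=0$ elsewhere. Then $Z_f(R,-C)=T(R,C;W)$, so
Theorem~\ref{Tables} is a special case of Theorem~\ref{TU}. Shorter
intervals give the same result for tables with bounded entries, and in
particular for the number of bipartite graphs with given degrees. We record
two more special cases.

\begin{corollary}\label{Cor}
\
\begin{itemize}
\item[(i)] Let $p(b)$ be the number of ways to write $b\in\Z^n$ as a
non-negative integer combination of the vectors $e_i-e_j$ with $i<j$. Then
$p(b)^2\geq p(b+v)\,p(b-v)$ for all $b,v\in\Z^n$.
\item[(ii)] Let $A$ be totally unimodular, let $b$ be an integer vector and
suppose that $P=\{x\geq 0:Ax=b\}$ is a polytope. Then the number of integer
points in $tP$ is a log-concave function of the integer $t\geq 0$.
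\end{itemize}
\end{corollary}

In both parts we take each $f_j$ to be the indicator function of a long
interval $[0,M]$. Part~(i) extends the inequality of~\cite{HMMS22} from
roots to arbitrary vectors $v$. Part~(ii) applies, for instance, to the
number of $n\times n$ tables all of whose line sums equal $t$.

For directed graphs we can determine exactly which inequalities of the
form~\eqref{main} are always valid. Call $b\in\Z^V$ a \emph{demand} if its
entries sum to zero, and write $b(U)=\sum_{v\in U}b_v$ for $U\subseteq V$.

\begin{theorem}\label{Flows}
Let $a,b,c,d\in\Z^V$ be demands with $a+b=c+d$. Then \eqref{main} holds for
every directed graph on $V$ and every weight $f$ if and only if $c(U)$ lies
between $a(U)$ and $b(U)$ for every $U\subseteq V$.
\end{theorem}

We do not settle Question~\ref{Barvinok} in full for $k\geq3$, but
Theorem~\ref{Flows} leads to the following partial answer.

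\begin{theorem}\label{Many}
Let $A$ be the incidence matrix of a directed graph and let $f$ be a
weight. Let $b,b_1,\ldots,b_k$ be demands with $b=\sum_i\alpha_ib_i$, where
the $\alpha_i$ are positive and sum to $1$. Suppose that each $b_i-b$ has
at most one positive entry or at most one negative entry. Then
\[
Z_f(b)\geq\prod_{i=1}^k Z_f(b_i)^{\alpha_i}.
\]
\end{theorem}

In particular, Question~\ref{Barvinok} has a positive answer whenever each
$(R_i,C_i)$ differs from $(R,C)$ in at most three entries.

Our method comes from Christofides' proof~\cite{Christofides09} of the
$q$-analogue of the four functions theorem of Ahlswede and
Daykin~\cite{AD78}. He fixes the union and the intersection of two sets,
multiplies the two weights into a single function of one set, and applies
the four functions theorem to two copies of this function. Both sides are
then squares, and the square root of the resulting inequality is the
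required comparison of coefficients. We do the same with the sum of two
integer vectors. In our setting there is no known inequality to start from,
so we start from one with a large constant and let the square root improve
it.

Bounding an optimal constant in terms of itself is also not new. Arguments
of this kind were used for Pr\'ekopa--Leindler type inequalities by
Cordero-Erausquin and Maurey~\cite{CM17} and by Halikias, Klartag and
Slomka~\cite{HKS21}. The discrete inequalities of~\cite{HKS21}, and the
earlier one of Klartag and Lehec~\cite{KL19}, round the midpoint of two
vectors by a monotone rule, such as taking floors and ceilings. Floors and
ceilings do not preserve margins. Finally, Borb\'enyi and
Csikv\'ari~\cite{BC20} proved that, in an Eulerian graph, no sequence of
out-degrees is realised by more orientations than the balanced one. This is
the comparison of one particular coefficient in~\eqref{main}.

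Section~2 contains the proofs. In Section~3 we show that a natural approach
to the remaining cases of Question~\ref{Barvinok} cannot work. The two
classical integrality results that we use are proved in an appendix.

\section{Proofs of Theorems~\ref{TU}, \ref{Flows} and~\ref{Many}}

Let $A$ be any integer matrix with $n$ columns. We call a quadruple
$(a,b,c,d)$ of integer vectors \emph{admissible} if $a+b=c+d$ and the
following holds: for every $z\in\Z^n$ with $Az=a-b$ there is a
$y\in\Z^n$ between $0$ and $z$ with $Ay=c-b$. All three theorems will follow
from the next statement.

\begin{theorem}\label{Admissible}
If $(a,b,c,d)$ is admissible, then for every weight $f$ we have
\[
Z_f(a;q)\,Z_f(b;q)\ll Z_f(c;q)\,Z_f(d;q).
\]
\end{theorem}

We carry out the deductions first.

\begin{proof}[Theorem~\ref{Admissible} implies Theorem~\ref{TU}]
Let $z\in\Z^n$ satisfy $Az=a-b$. The real vector $y=\alpha z$ satisfies
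\[
Ay=c-b\qquad\text{and}\qquad \min(0,z_j)\leq y_j\leq\max(0,z_j)
\quad\text{for all }j.
\]
By Lemma~\ref{HK} this system has an integer solution. Hence $(a,b,c,d)$ is
admissible and \eqref{main} holds.

For the last assertion we may assume that $a\neq b$ and $Z_f(a)Z_f(b)>0$.
Let $b=p_0,p_1,\ldots,p_\ell=a$ be the integer points of the segment from
$b$ to $a$, in order, and put $\zeta_i=Z_f(p_i)$. These points are equally
spaced, so \eqref{main} gives
\[
\zeta_0\zeta_\ell\leq\zeta_i\zeta_{\ell-i}\qquad\text{and}\qquad
\zeta_{i-1}\zeta_{i+1}\leq\zeta_i^2\qquad\text{for }0<i<\ell.
\]
The first inequality shows that every $\zeta_i$ is positive, and the second
then shows that $\log\zeta_i$ is concave in $i$. Since $c=p_{\alpha\ell}$,
the assertion follows.
\end{proof}

\begin{proof}[Theorem~\ref{Admissible} implies Theorem~\ref{Flows}]
Suppose that $c(U)$ lies between $a(U)$ and $b(U)$ for every $U$. We check
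that $(a,b,c,d)$ is admissible. Let $Az=a-b$. Reversing an arc and changing
the sign of the corresponding coordinates of $y$ and $z$ affects neither
$Ay$ nor $Az$, so we may assume that $z\geq0$. Write $z^+(U)$ for the sum of
$z$ over the arcs leaving $U$. Then $(a-b)(U)\leq z^+(U)$, and therefore
\[
(c-b)(U)\leq\max\{0,(a-b)(U)\}\leq z^+(U)
\qquad\text{for every }U\subseteq V.
\]
Lemma~\ref{Gale} now provides an integer vector $y$ with $0\leq y\leq z$
and $Ay=c-b$.

Conversely, suppose that $c(U)$ does not lie between $a(U)$ and $b(U)$. Then
both $U$ and $V\setminus U$ are non-empty. Form a tree from a path on $U$, a
path on $V\setminus U$ and one arc $j_0$ from $U$ to $V\setminus U$. On a
tree, each demand $h$ is equal to $Ax$ for exactly one integer vector
$x=x^h$, and here $x^h_{j_0}=h(U)$. Let $f$ be the indicator function of the
set of vectors between $x^a$ and $x^b$. Then $Z_f(a)=Z_f(b)=1$ and
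$Z_f(c)=0$, so \eqref{main} fails.
\end{proof}

\begin{proof}[Theorem~\ref{Flows} implies Theorem~\ref{Many}]
We may assume that every $Z_f(b_i)$ is positive. Choose $x^i$ with
$Ax^i=b_i$ and $f(x^i)>0$. The real vector $x=\sum_i\alpha_ix^i$ satisfies
$Ax=b$, and each $x_j$ lies in the convex hull of the support of $f_j$. By
Lemma~\ref{HK} there is an integer vector with the same properties, so
$Z_f(b)>0$. For a demand $\delta$ and vertices $u,v$ we put
\[
\rho(\delta)=\frac{Z_f(b+\delta)}{Z_f(b)}\qquad\text{and}\qquad
r(u,v)=\rho(e_u-e_v).
\]

For any $u,v,w$ and any $U\subseteq V$, the number $0$ lies between
$(e_u-e_v)(U)$ and $(e_v-e_w)(U)$, as one sees by considering the cases
$v\in U$ and $v\notin U$. Theorem~\ref{Flows} therefore gives
\[
r(u,v)\,r(v,w)\leq r(u,w).
\]
Since $r(u,u)=1$, the product of $r$ over the arcs of any directed cycle in
the complete directed graph on $V$ is at most $1$.

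Next let $\delta$ be a demand whose only positive entry is at $u$, and let
$\delta_v<0$. If $u\in U$, then $\delta(U)=\sum_{w\notin U}|\delta_w|$ and
so $0\leq(e_u-e_v)(U)\leq\delta(U)$. If $u\notin U$, then
$\delta(U)=-\sum_{w\in U}|\delta_w|$ and so
$\delta(U)\leq(e_u-e_v)(U)\leq0$. Applying Theorem~\ref{Flows} to the
demands $b+\delta$, $b$, $b+e_u-e_v$ and $b+\delta-e_u+e_v$, we obtain
\[
\rho(\delta)\leq r(u,v)\,\rho(\delta-e_u+e_v).
\]
By induction, $\rho(\delta)\leq\prod_{v\neq u}r(u,v)^{|\delta_v|}$. The same
argument shows that $\rho(\delta)\leq\prod_{u\neq v}r(u,v)^{\delta_u}$ if
the only negative entry of $\delta$ is at $v$.

Consequently, for each $i$ there are non-negative integers $t_i(u,v)$ such
that
\[
b_i-b=\sum_{u\neq v}t_i(u,v)(e_u-e_v)\qquad\text{and}\qquad
\rho(b_i-b)\leq\prod_{u\neq v}r(u,v)^{t_i(u,v)}.
\]
Put $t=\sum_i\alpha_it_i$. As $\sum_i\alpha_i(b_i-b)=0$, the function $t$ is
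a non-negative circulation, and hence a non-negative combination of
directed cycles. It follows that
\[
\prod_{i=1}^k\rho(b_i-b)^{\alpha_i}\leq\prod_{u\neq v}r(u,v)^{t(u,v)}\leq1.
\qedhere
\]
\end{proof}

It remains to prove Theorem~\ref{Admissible}. Fix $A$, an admissible
quadruple $(a,b,c,d)$ and a positive integer $L$. Let $\mathcal{F}$ be the
set of all weights $f$ on $\Z^n$ such that the support of each factor $f_j$
has at most $L$ elements. We need two lemmas. The first is a crude form of
the inequality.

\begin{lemma}\label{Crude}
For every $f\in\mathcal{F}$ we have
$Z_f(a)Z_f(b)\leq L^{2n}\,Z_f(c)Z_f(d)$.
\end{lemma}

\begin{proof}
Let $x,x'\in\Z^n$ satisfy $Ax=a$ and $Ax'=b$. By admissibility there is an
integer vector $y$ between $0$ and $x-x'$ with $Ay=c-b$. The vector $x'+y$
lies between $x$ and $x'$, and we have $A(x'+y)=c$ and $A(x-y)=d$. Applying
\eqref{lc} in each coordinate gives
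\[
f(x)f(x')\leq f(x'+y)\,f(x-y)\leq Z_f(c)Z_f(d).
\]
Now sum over the at most $L^{2n}$ pairs $(x,x')$ for which the left-hand
side is non-zero.
\end{proof}

The second lemma is the analogue of the main step
of~\cite{Christofides09}.

\begin{lemma}\label{Square}
Let $K\geq0$ and suppose that $Z_f(a)Z_f(b)\leq K\,Z_f(c)Z_f(d)$ for every
$f\in\mathcal{F}$. Then for every $f\in\mathcal{F}$,
\[
Z_f(a;q)\,Z_f(b;q)\ll\sqrt{K}\,Z_f(c;q)\,Z_f(d;q).
\]
\end{lemma}

\begin{proof}
Fix $f\in\mathcal{F}$ and $s\in\Z^n$. We compare the coefficients of
$q_1^{s_1}\cdots q_n^{s_n}$ in the two products. Both vanish unless
$As=a+b=c+d$, so assume that this holds, and define
\[
g(x)=f(x)\,f(s-x).
\]
The factors of $g$ are the functions $f_j(x_j)f_j(s_j-x_j)$. Property
\eqref{lc} is preserved by reflections and by products, and the support of
the $j$th factor is contained in that of $f_j$. Thus $g\in\mathcal{F}$.

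If $Ax=a$ then $A(s-x)=b$, so the coefficient in $Z_f(a;q)Z_f(b;q)$ is
\[
\sum_{x:\ Ax=a}f(x)f(s-x)=Z_g(a).
\]
In the same way, the coefficient in $Z_f(c;q)Z_f(d;q)$ is $Z_g(c)$. The
involution $x\mapsto s-x$ preserves $g$. It exchanges the solutions of
$Ax=a$ with those of $Ax=b$, and the solutions of $Ax=c$ with those of
$Ax=d$. Hence $Z_g(a)=Z_g(b)$ and $Z_g(c)=Z_g(d)$. Our hypothesis, applied
to $g$, now reads
\[
Z_g(a)^2\leq K\,Z_g(c)^2,
\]
and taking square roots completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Admissible}]
The set of constants $K\geq0$ which satisfy the hypothesis of
Lemma~\ref{Square} is closed, and it is non-empty by Lemma~\ref{Crude}. Let
$K$ be its least element. Setting $q_1=\cdots=q_n=1$ in the conclusion of
Lemma~\ref{Square}, we see that $\sqrt{K}$ belongs to the same set. So
$K\leq\sqrt{K}$, which means that $K\leq1$. Lemma~\ref{Square} now gives the
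theorem for every $f\in\mathcal{F}$. Since $L$ was arbitrary, this covers
all weights.
\end{proof}

\section{A stronger conjecture which fails}

One might hope to answer Question~\ref{Barvinok} for all $k$ by averaging
the margins two at a time. The midpoint of two integer vectors need not be
an integer vector, so this calls for a statement such as the following. Here
a single letter denotes a pair of margins, regarded as a vector in
$\Z^{m+n}$.

\begin{conjecture}\label{False}
For any integer margins $a$ and $b$ there are integer margins $c$ and $d$
such that $c+d=a+b$, every entry of $c-d$ is $0$, $1$ or $-1$, and
$T(a)T(b)\leq T(c)T(d)$.
\end{conjecture}

Suppose that this were true, and take a list of margins whose mean is an
integer vector. If they are not all equal, then two of them differ by at
least $2$ in some entry. Replacing these two as in the conjecture would not
decrease the product of the values of $T$, and would strictly decrease the
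sum of the squares of all the entries. After finitely many steps we would
obtain the unweighted inequality of Question~\ref{Barvinok} for rational
$\alpha_i$.

Conjecture~\ref{False} does hold when $a+b$ has at most two odd entries.
Indeed, the corresponding demands can then be chosen so that $c-d$ is zero
or of the form $e_u-e_v$. For every $U$, the integer $c(U)$ is then within
$1/2$ of $(a(U)+b(U))/2$, and so Theorem~\ref{Flows} applies. With four odd
entries the conjecture is false, as the following $4\times2$ example shows.

\begin{center}
\begin{tabular}{c|c|c|c}
    & row sums    & column sums & number of tables \\ \hline
$a$ & $(1,1,1,1)$ & $(2,2)$     & $6$ \\ \hline
$b$ & $(0,0,0,0)$ & $(0,0)$     & $1$ \\ \hline
$c$ & $(1,1,0,0)$ & $(1,1)$     & $2$ \\ \hline
$d$ & $(0,0,1,1)$ & $(1,1)$     & $2$
\end{tabular}
\end{center}

Up to a permutation of the rows, the displayed $c$ and $d$ are the only
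margins with $c+d=a+b$ whose entries differ by at most $1$. We have
$T(a)T(b)=6$ but $T(c)T(d)=4$. This example does not contradict the
inequality of Question~\ref{Barvinok}, since $(a+b)/2$ is not an integer
vector. For $k\geq3$ we know neither a proof of that inequality in general
nor a counterexample.

\appendix
\section{}

For the reader's convenience we prove the two integrality results used in
Section~2. The first is due to Hoffman and Kruskal~\cite{HK56}.

\begin{lemma}\label{HK}
Let $A$ be totally unimodular and let $h,l,u$ be integer vectors. If the
system $Ay=h$, $l\leq y\leq u$ has a real solution, then it has an integer
solution.
\end{lemma}

\begin{proof}
The real solutions form a non-empty polytope. Let $y$ be one of its vertices
and put $J=\{j:l_j<y_j<u_j\}$. The coordinates of $y$ outside $J$ are
integers. The columns of $A$ indexed by $J$ are linearly independent, since
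otherwise $y$ could be moved in two opposite directions inside the polytope.
Hence some $|J|$ rows of these columns form an invertible matrix. Its
determinant is $\pm1$, so by Cramer's rule the coordinates in $J$ are
integers as well.
\end{proof}

The second is due to Gale~\cite{Gale57}.

\begin{lemma}\label{Gale}
Let $A$ be the incidence matrix of a directed graph on $V$, let $z\geq0$ be
an integer vector indexed by the arcs, and let $h$ be a demand. Suppose that
$h(U)\leq z^+(U)$ for every $U\subseteq V$, where $z^+(U)$ is the sum of $z$
over the arcs leaving $U$. Then $Ay=h$ for some integer vector $y$ with
$0\leq y\leq z$.
\end{lemma}

\begin{proof}
Choose an integer vector $y$ with $0\leq y\leq z$ which minimises
$\sum_v|h_v-(Ay)_v|$, and suppose that $Ay\neq h$. As both vectors are
demands, there is a vertex $u$ with $(Ay)_u<h_u$. Let $U$ be the set of
vertices which can be reached from $u$ by traversing arcs $j$ with $y_j<z_j$
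forwards and arcs $j$ with $y_j>0$ backwards. No $v\in U$ has $(Ay)_v>h_v$,
because sending one more unit along a path from $u$ to $v$ would decrease
the sum. Thus $(Ay)(U)<h(U)$. On the other hand, $y$ agrees with $z$ on the
arcs leaving $U$ and vanishes on the arcs entering $U$. So
$(Ay)(U)=z^+(U)\geq h(U)$, a contradiction.
\end{proof}

\end{document}
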